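\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pit}{\widetilde\Pi}

\title[Modifications with no extremal metric]{Modifications of projective manifolds with no extremal K\"ahler metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a projective manifold of dimension at least three on which finitely many curves suffice to certify that a $(1,1)$-class is pseudoeffective. Examples include all Fano manifolds, toric manifolds and manifolds with $b_2=1$. We prove that $Y$ has a smooth projective modification which admits no extremal metric in any K\"ahler class, and on which one fixed curve destabilizes every polarization. In particular, the birational class of every Calabi--Yau hypersurface of dimension at least three contains such a manifold. For an arbitrary projective manifold of dimension at least three, we construct a modification on which all polarizations close to the pullback of an ample class are K-unstable. Thus the known existence theorems for smooth blowups do not extend to birational morphisms.
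\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $X$ be a compact K\"ahler manifold of dimension $n$. Following Calabi \cite{Cal82}, a K\"ahler metric on $X$ is \emph{extremal} if the $(1,0)$-gradient of its scalar curvature is holomorphic. Constant scalar curvature K\"ahler (cscK) metrics are the main example, and the only one if $X$ has no holomorphic vector fields. The existence problem is usually posed in a fixed K\"ahler class. Here we ask whether $X$ has such a metric in \emph{some} class, and how the answer changes within a birational class.

Much is known in the positive direction. Arezzo--Pacard \cite{AP06} showed that cscK metrics lift to blowups of points in the absence of holomorphic vector fields, and Seyyedali--Sz\'ekelyhidi \cite{SS20} treated centers of codimension at least three. Boucksom--Jonsson--Trusiani \cite{BJT} extended this to all smooth centers and, more generally, to birational morphisms \emph{of Fano type}. Smooth minimal models carry cscK metrics, by Jian--Shi--Song \cite{JSS19} and Sj\"ostr\"om Dyrefelt \cite{SD20}. Recently Sj\"ostr\"om Dyrefelt \cite{SD26} proved that every projective manifold has a blowup with a cscK metric, so every birational class contains a cscK model.

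These results leave two questions. First, do extremal metrics lift along an arbitrary birational morphism of projective manifolds, or is a hypothesis such as Fano type needed? Second, which birational classes also contain a smooth model with no extremal metric at all? For surfaces every birational morphism is a composition of point blowups, and every smooth projective surface of nonnegative Kodaira dimension has a cscK metric \cite{AP06,JSS19}. We show that the situation is different in every dimension $n\ge3$.

\subsection{Modifications on which every class is unstable}
We consider projective manifolds $Y$ with the following property.
\begin{equation}\tag{F}\label{F}
\begin{minipage}{0.85\textwidth}
There are irreducible curves $C_1,\dots,C_r\subset Y$ such that every class $\beta\in H^{1,1}(Y,\RR)$ with $\beta\cdot C_i\ge0$ for all $i$ is pseudoeffective.
\end{minipage}
\end{equation}
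It holds if $h^{1,1}(Y)=1$. It also holds if $h^{2,0}(Y)=0$ and the cone of curves is generated by finitely many curves, as for Fano and toric manifolds. By compactness, it holds as well if $h^{2,0}(Y)=0$ and every nonzero nef class is big.

\begin{thm}\label{thm:main}
Let $Y$ be a projective manifold of dimension $n\ge3$ satisfying \eqref{F}. Then there are a projective manifold $X$, a birational morphism $X\to Y$ and a smooth curve $Z\subset X$ such that
\begin{enumerate}[\rm(i)]
\item every ample $\QQ$-class on $X$ is slope unstable with respect to $Z$, and hence K-unstable;
\item no K\"ahler class on $X$ contains an extremal metric.
\end{enumerate}
\end{thm}

\noindent No assumption is made on the canonical class of $Y$. The theorem applies to projective space and to the quintic threefold alike, and it gives the following.

\begin{cor}\label{cor:kodaira}
For every $n\ge3$ and every $\kappa\in\{-\infty,0,1,\dots,n\}$ there is a projective $n$-fold of Kodaira dimension $\kappa$ with no extremal K\"ahler metric.
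\end{cor}

\subsection{Classes close to a pullback}
Without \eqref{F}, the same construction rules out the classes in which the lifting theorems above produce their metrics.

\begin{thm}\label{thm:adiabatic}
Let $Y$ be any projective manifold of dimension $n\geq3$. There is a birational morphism $f:X\to Y$ from a projective manifold with the following property. For every ample class $\beta_0$ on $Y$, all ample $\QQ$-classes on $X$ sufficiently close to $f^*\beta_0$ are K-unstable.
\end{thm}

\noindent In particular, the Fano type hypothesis cannot be removed from \cite[Corollary B]{BJT}. Our manifolds arise from $Y$ by a sequence of smooth blowups followed by a single smooth blowdown, which has a further consequence.

\begin{cor}\label{cor:flop}
In Theorem \ref{thm:main}, suppose that $Y$ has a cscK metric and no nonzero holomorphic vector fields. Then $X$ is a smooth blowdown of a manifold with a cscK metric. If $n=3$, then $X$ is also an Atiyah flop of such a manifold.
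\end{cor}

\subsection{Comparison with earlier work}
The classical examples of K\"ahler manifolds with no extremal metric, due to Levine \cite{Lev85} and Burns--De Bartolomeis \cite{BdB88}, are ruled surfaces. On manifolds of general type, Ross \cite{Ros06}, Panov--Ross \cite{PR09} and Stoppa \cite{Sto09} found individual classes without cscK metrics. The mechanism of instability that we use is that of Panov--Ross, within the slope theory of Ross--Thomas \cite{RT06}: a negative curve of high genus destabilizes when it is nearly contracted. It is closely related to Odaka's theorem that K-semistability restricts singularities \cite{Oda13}.

That mechanism applies near one face of the ample cone. Our task is to build, over a given $Y$, a manifold whose \emph{entire} ample cone lies near such a face. We blow up a point, and then a curve whose branches meet both a line $\ell$ and a curve $Z$ in the exceptional divisor. The intersection numbers are arranged so that $Z$ has small degree whenever $\ell$ has negative degree. We then flip $\ell$, which makes its degree negative for every ample class. The flip is carried out by repeated blowups in the manner of Reid's pagoda \cite{Rei83}. Finally, a blowup away from $Z$ forces the whole configuration to be small compared with $Y$. That step uses the observation behind Hironaka's example \cite{Hir62}, that the order in which two intersecting centers are blown up imposes an inequality on ample classes.

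\section{Preliminaries}\label{sec:prelim}

\subsection{Blowups}
We use the same letter for a divisor, its class and their pullbacks. Thus the name of an exceptional divisor refers to its total transform on later models. Curves are irreducible unless stated otherwise. If $C$ is a curve not contained in a subvariety $Z$, we write $i(C,Z)$ for the degree of the divisor defined by $\cI_Z$ on the normalization of $C$. This is the intersection number of the strict transform of $C$ with the exceptional divisor of the blowup of $Z$.

Blowing up a connected submanifold of codimension $e\geq 2$, with exceptional divisor $E$, adds $\RR E$ to $H^{1,1}$ and $(e-1)E$ to the canonical class. If a submanifold $V$ contains the center, then its strict transform $V'$ has normal bundle
\begin{equation}\label{eq:normal}
N_{V'}=N_V\otimes\cO(-E).
\end{equation}
If the center is a divisor in $V$, then $V'\cong V$ and $E|_{V'}$ is the center. Two submanifolds whose transverse intersection is the center have disjoint strict transforms.

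\subsection{Slope stability with respect to a curve}
Let $\alpha$ be an ample $\QQ$-class on a projective $n$-fold $X$, and set
\[
c=n\frac{K_X\cdot\alpha^{n-1}}{\alpha^n}.
\]
Let $Z\subset X$ be a smooth curve, and let $\widehat X$ be its blowup, with exceptional divisor $D$. The \emph{Seshadri constant} of $Z$ is the largest $s$ for which $\alpha-sD$ is nef. The pair $(X,\alpha)$ is \emph{slope semistable with respect to $Z$} if
\[
I(s):=\int_0^s\Bigl(n(K_{\widehat X}+D)\cdot(\alpha-tD)^{n-1}-c\,(\alpha-tD)^n\Bigr)dt\ \ge\ 0
\]
for all $s>0$ up to the Seshadri constant. This is the inequality $\mu_s(\cI_Z)\le\mu(X)$ of \cite[\S3]{RT06}, with denominators cleared. By \cite[Theorem 4.2]{RT06} it holds if $(X,\alpha)$ is K-semistable, and by Donaldson \cite{Don05} the pair is K-semistable if $\alpha$ contains a cscK metric.

\begin{lem}\label{lem:slope}
Let $Z$ have genus $g$, and put $\theta=\alpha\cdot Z$, $\nu=\deg N_Z^*$ and $\rho=2g-2-(n-2)\nu$. Then
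\[
\frac{I(s)}{s^{n-1}}=-\rho s+n(n-1)\theta+c\Bigl(\theta s+\frac{\nu s^2}{n+1}\Bigr).
\]
\end{lem}

\begin{proof}
Write $P=\alpha-tD$. On the projective bundle $D\to Z$, the class $-D|_D$ is the tautological class, with top power $\nu$. Hence
\[
D\cdot P^{n-1}=(n-1)\theta t^{n-2}+\nu t^{n-1},\qquad K_X\cdot D\cdot P^{n-2}=(K_X\cdot Z)\,t^{n-2}.
\]
Integrating in $t$ gives
\[
\alpha^n-P^n=n\theta t^{n-1}+\nu t^n,\qquad K_X\cdot(\alpha^{n-1}-P^{n-1})=(K_X\cdot Z)\,t^{n-1}.
\]
Since $K_{\widehat X}+D=K_X+(n-1)D$, the integrand of $I(s)$ equals
\[
-nK_X\cdot(\alpha^{n-1}-P^{n-1})+n(n-1)D\cdot P^{n-1}+c(\alpha^n-P^n).
\]
Now integrate, and use $K_X\cdot Z=2g-2+\nu$.
\end{proof}

\section{A configuration of curves over one point}\label{sec:config}

\noindent Throughout Sections \ref{sec:config}--\ref{sec:cone}, $Y$ is any projective manifold of dimension $n\ge3$, $A$ is a very ample divisor and $p\in Y$ is a point. Let $Y_1$ be the blowup of $p$, with exceptional divisor $\Pi\cong\PP^{n-1}$, and let $\lambda=-\Pi|_\Pi$ be the hyperplane class. The class $A-\Pi$ is base point free and $2A-\Pi$ is ample. We fix
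\[
m=3n,\qquad k=m+2,\qquad \delta=m^{n-2}.
\]

\subsection{Two curves and a finite set}
Choose general forms $F_1,\dots,F_{n-2}$ of degree $m$ and general linear forms $L_1,\dots,L_{n-2}$ on $\Pi$. They define a smooth connected curve and a line,
\[
Z=\{F_1=\dots=F_{n-2}=0\},\qquad \ell=\{L_1=\dots=L_{n-2}=0\}.
\]
The curve $Z$ has degree $\delta$, and its genus satisfies $2g-2=\delta((n-2)m-n)$. The two curves are disjoint if $n\ge4$, and meet transversally if $n=3$.

Let $R$ and $R'$ be general forms of degrees $m+1$ and $2$, and put $Q=L_1R+F_1R'$. This form of degree $k$ has $k\delta$ simple zeros on $Z$ and $k$ simple zeros on $\ell$, and it vanishes on $Z\cap\ell$. Pick a zero $z_0$ of $R$ on $Z$, so that $z_0\notin\ell$, and define
\[
\Sigma=\bigl(\{Q=0\}\cap(Z\cup\ell)\bigr)\setminus\{z_0\}.
\]
Then
\begin{equation}\label{eq:count}
\#(\Sigma\cap\ell)=k,\qquad \#(\Sigma\cap Z)=k\delta-1,\qquad Z\cap\ell\subset\Sigma .
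\end{equation}

Let $\Pit$ be the blowup of $\Pi$ at $\Sigma$, with exceptional divisors $e_q\cong\PP^{n-2}$ for $q\in\Sigma$. We keep the names $Z$ and $\ell$ for the strict transforms, which are disjoint. Set
\[
N=k\lambda-\sum_{q\in\Sigma}e_q,\qquad\text{so that}\qquad N\cdot\ell=0,\quad N\cdot Z=1.
\]

\begin{lem}\label{lem:N}
Let $C\subset\Pit$ be a curve different from $Z$ and $\ell$.
\begin{enumerate}[\rm(a)]
\item If $C$ lies in no $e_q$, then $N\cdot C\ge\lambda\cdot C+i(C,Z)+i(C,\ell)$.
\item If $C\subset e_q$, then $N\cdot C\ge\max\{1,\,i(C,Z),\,i(C,\ell)\}$.
\end{enumerate}
Moreover, $N$ is semiample, and $\ell$ is the only curve on which it has degree zero.
\end{lem}

\begin{proof}
In case (a), some $F_i$ and some $L_j$ do not vanish identically on $C$. They give effective divisors in the classes
\[
m\lambda-\sum_{q\in\Sigma\cap Z}e_q\qquad\text{and}\qquad\lambda-\sum_{q\in\Sigma\cap\ell}e_q
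\]
which contain $Z$ and $\ell$ respectively, and do not contain $C$. Their degrees on $C$ are at least $i(C,Z)$ and $i(C,\ell)$. Adding these two inequalities and using $e_q\cdot C\geq0$ proves (a).

In case (b), $N\cdot C$ is the degree of $C$ in $e_q\cong\PP^{n-2}$. Each of $Z$ and $\ell$ meets $e_q$ transversally in at most one point, and the multiplicity of $C$ at a point is at most its degree. This proves (b), and it follows that $\ell$ is the only curve of degree zero.

The form $Q$ and the products $F_iL_jL$, with $L$ an arbitrary linear form, define sections of $N$. Their common zero set in $\Pi$ is $\Sigma\cup\{z_0\}$. At a point $q\in\Sigma$ lying on only one of the two curves, their differentials span the cotangent space, so there is no base point on $e_q$. If $q\in Z\cap\ell$, then $n=3$ and $dQ(q)\neq0$, so there is at most one base point on $e_q$. Thus $N$ has finite base locus, and it is semiample by Zariski's theorem \cite[\S2.1]{Laz04}.
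\end{proof}

\subsection{A connected curve through the finite set}
We shall blow up $\Sigma$ by blowing up a curve in $Y_1$. It is essential that this curve is connected, since all points of $\Sigma$ then receive the same coefficient in any class.

\begin{lem}\label{lem:Gamma}
There are a smooth connected curve $\Gamma\subset Y_1$ and a germ of a smooth analytic surface $V\subset Y_1$ along $\ell$ such that
\begin{enumerate}[\rm(a)]
\item $\Gamma$ meets $\Pi$ transversally, and $\Gamma\cap\Pi=\Sigma$;
\item $V$ meets $\Pi$ transversally along $\ell$, and contains the germs of $\Gamma$ at the $k$ points of $\Sigma\cap\ell$;
\item $\ell^2=-1$ on $V$, and $N_V|_\ell\cong\cO(1)^{\oplus(n-2)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Take local coordinates $(x,y,z)$ at $p$, with $z=(z_1,\dots,z_{n-2})$, such that $\ell$ corresponds to the plane $z=0$ and $x\ne0$ at the points of $\Sigma\cap\ell$. For each $q\in\Sigma$, choose $n-1$ general sections of a large multiple of $A$ whose $(k+1)$-jets at $p$ are linear equations of the line with direction $q$. By Bertini's theorem they cut out a smooth curve. Since $n\geq3$, these curves may be chosen pairwise disjoint away from $p$. Their strict transforms form a smooth, disconnected curve $\Gamma_0\subset Y_1$ satisfying (a).

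Let $T\subset Y_1$ be a general complete intersection surface of large degree containing $\Gamma_0$. It is connected and smooth. Indeed, smoothness along $\Gamma_0$ holds because $n-2$ general sections of a globally generated bundle of rank $n-1$ on a curve are everywhere independent. Choose $j\ge k+1$ such that $\cO_T(\Gamma_0+j(2A-\Pi))$ is very ample, and let $s'$ be a general section of it. Let $s_0$ and $s_\Pi$ be the sections on $T$ defining $\Gamma_0$ and $\Pi\cap T$, and let $s_A$ be a section of $A$ with $s_A(p)\ne0$. Define
\[
\Gamma=\{s_0\,s_A^{2j}+s_\Pi^{\,j}\,s'=0\}\subset T .
\]
This is a general member of a linear system which has base locus $\Sigma$ and embeds $T\setminus\Pi$. Hence it is irreducible, and smooth away from $\Sigma$. It has the same scheme-theoretic intersection with $j\Pi$ as $\Gamma_0$. So it is smooth at $\Sigma$ too, and satisfies (a).

It also follows that the branch of $\Gamma$ through $q\in\Sigma\cap\ell$ has the form
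\[
y=y_q(x)=c_qx+O(x^2),\qquad z=z_q(x)=O(x^{k+1}),
\]
with distinct constants $c_q$. Consider the interpolation polynomial
\[
h(x,y)=\sum_{q\in\Sigma\cap\ell}z_q(x)\prod_{q'\in(\Sigma\cap\ell)\setminus\{q\}}\frac{y-y_{q'}(x)}{y_q(x)-y_{q'}(x)} .
\]
Each denominator product vanishes to order exactly $k-1$. Thus $h$ is holomorphic and vanishes to order at least two at the origin. The smooth surface germ $\{z=h(x,y)\}$ contains the $k$ branches and is tangent to $\{z=0\}$. Its strict transform $V$ satisfies (b), and (c) follows from \eqref{eq:normal}.
\end{proof}

\noindent We write $\overline\Gamma$ for the image of $\Gamma$ in $Y$.

\section{Construction and projectivity of the modification}\label{sec:model}

\subsection{The tower of blowups}\label{subsec:tower}
The construction involves one further center $W$, which will be specified in Section \ref{sec:proofs}. For now we assume one of the following:
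\begin{itemize}
\item $W$ is a connected submanifold of $Y$ of codimension two which meets $\overline\Gamma$, and which lies in a divisor $S\in|m_0A|$ with $p\notin S$;
\item $W$ and $S$ are empty, and $m_0=0$.
\end{itemize}
Blow up $Y_1$ along $W$, with exceptional divisor $G$, and \emph{then} blow up the strict transform of $\Gamma$, with exceptional divisor $E$. Call the result $M_0$. Its fiber over $p$ is $\Pit$, and $-k\Pi-E$ restricts to $N$ on $\Pit$. We denote this class on $M_0$ by $N$ as well.

\begin{lem}\label{lem:Z}
The conormal bundle of $Z$ in $M_0$ is ample, of degree
\[
\nu=\delta+(n-2)(2\delta-1).
\]
Moreover, $\rho=2g-2-(n-2)\nu\ge3n^2$.
\end{lem}

\begin{proof}
The conormal bundle of $\Pit$ has degree $\delta$ on $Z$. By \eqref{eq:normal} and \eqref{eq:count}, the conormal bundle of $Z$ in $\Pit$ is a sum of $n-2$ line bundles of degree $(k\delta-1)-m\delta=2\delta-1$. This proves the first assertion. Since $\nu\le(2n-3)\delta$ and $m=3n$, we get
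\[
\rho\ \ge\ \delta\bigl((n-2)(n+3)-n\bigr)=\delta(n^2-6)\ \ge\ 3n\cdot n .\qedhere
\]
\end{proof}

Near $\ell$, the curve $\Gamma$ is a divisor in $V$ of degree $k$ on $\ell$. So the strict transform of $V$ in $M_0$ is isomorphic to $V$, and its normal bundle restricts to $\cO(1-k)^{\oplus(n-2)}$ on $\ell_0:=\ell$. We use the name $V$ for all its strict transforms. For $j=1,\dots,m+1$, let $M_j$ be the blowup of $M_{j-1}$ along $\ell_{j-1}$, with exceptional divisor $E_j$, and let $\ell_j=V\cap E_j$. Each $\ell_j$ is the $(-1)$-curve of $V$. By \eqref{eq:normal}, each blowup twists $N_V|_{\ell_j}$ by $\cO(1)$. Hence
\begin{equation}\label{eq:Nell}
N_{\ell_j}\cong\cO(-1)\oplus\cO(1-k+j)^{\oplus(n-2)}\qquad(0\le j\le m),
\end{equation}
where the normal sequence splits because $H^1(\PP^1,\cO(k-j-2))=0$.

In particular $N_{\ell_m}\cong\cO(-1)^{\oplus(n-1)}$. So $E_{m+1}\cong\PP^1\times\PP^{n-2}$, and its normal bundle is $\cO(-1,-1)$. Put $M=M_{m+1}$. By the Fujiki--Nakano criterion \cite{FN72}, there is a smooth blowdown
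\[
\mu:M\longrightarrow X
\]
onto a compact complex manifold, contracting $E_{m+1}$ onto $\PP^{n-2}$. The fibers of $\mu$ lie over $p$, so we obtain a bimeromorphic holomorphic map $f:X\to Y$. The manifolds $X$ and $M_0$ coincide near $Z$. The curve $\sigma=\ell_{m+1}$ is a fiber of $\mu$, and by restricting to $V$ we find
\begin{equation}\label{eq:sigma}
\Pi\cdot\sigma=-1,\qquad E\cdot\sigma=k,\qquad G\cdot\sigma=0,\qquad E_j\cdot\sigma=-1\quad(1\le j\le m+1).
\end{equation}

The surface $V$ is transverse to $\Pit$ along $\ell_0$ and to $E_j$ along $\ell_j$. Hence the strict transforms in $M$ of $\Pit$ and of $E_j$, for $j\le m$, are
\[
\Pi'=\mathrm{Bl}_\ell\,\Pit,\qquad E_j'=\mathrm{Bl}_{\ell_j}E_j ,
\]
and $E_j'$ is disjoint from $E_i$ for $i>j+1$. The fiber of $M\to Y$ over $p$ is the union of $\Pi',E_1',\dots,E_m'$ and $E_{m+1}$. Since $\ell_0\subset\Pit$ and $\ell_j\subset E_j$, the total transforms satisfy
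\begin{equation}\label{eq:chain}
\Pi\ge E_1\ge E_2\ge\dots\ge E_{m+1}
\end{equation}
as effective divisors.

\subsection{Projectivity}

\begin{prop}\label{prop:projective}
The manifold $X$ is projective.
\end{prop}

\begin{proof}
Fix integers $b_1>b_2>\dots>b_{m+1}>0$, and put
\[
B=\Bigl(\sum_{j=1}^{m+1}b_j\Bigr)\Pi-\sum_{j=1}^{m+1}b_jE_j .
\]
By \eqref{eq:sigma}, both $N$ and $B$ have degree zero on $\sigma$, so they descend to line bundles on $X$. We claim that for $a\gg0$ the restriction of $aN+B$ to each component of the fiber of $M$ over $p$ is semiample, and that its curves of degree zero are exactly the curves contracted by $\mu$. Note that $N$ is trivial on $E_1',\dots,E_m'$ and on $E_{m+1}$.

On $E_{m+1}$, the bundle $B$ is $\cO(0,b_{m+1})$, so the claim holds there.

Let $1\le j\le m$. By \eqref{eq:Nell}, the conormal bundle of $\ell_{j-1}$ is $\cO(1)\oplus\cO(k-j)^{\oplus(n-2)}$, with $k-j\ge2$. On $E_j$, let $\eta=-E_j|_{E_j}$ be the tautological class, which is ample, and let $\varphi$ be the class of a fiber over $\ell_{j-1}$. The class $\eta-\varphi$ is base point free and contracts only $\ell_j$. The sections of $\eta-(k-j)\varphi$ generate the ideal of $\ell_j$. Therefore
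\[
\zeta=\eta-(k-j)\varphi-E_{j+1}
\]
is base point free on $E_j'$, and it is relatively ample over $E_j$. The divisors $\Pi,E_1,\dots,E_{j-1}$ all restrict to $-\varphi$ on $E_j'$. Using $k-j-1=m+1-j$, we obtain
\begin{align*}
B|_{E_j'}&=-\Bigl(\sum_{i\ge j}b_i\Bigr)\varphi+b_j\eta-b_{j+1}E_{j+1}\\
&=(b_j-b_{j+1})(\eta-\varphi)+b_{j+1}\zeta+\Bigl(\sum_{i=j+1}^{m+1}(b_{j+1}-b_i)\Bigr)\varphi .
\end{align*}
For $j<m$ all three coefficients are positive, so $B|_{E_j'}$ is ample. For $j=m$ the first two are positive and the last is zero. Then $B|_{E_m'}$ is semiample, and any curve of degree zero lies over $\ell_m$. Such a curve lies in $E_{m+1}$, so it is a fiber of $\mu$.

On $\Pi'$, the class $N$ is semiample by Lemma \ref{lem:N}, and every curve that it contracts lies in $\Pi'\cap E_1'$. Since $B$ is ample on $E_1'$, the class $aN+B$ is ample on $\Pi'$ for $a\gg0$. This proves the claim.

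It follows that $aN+B$ is ample on the normalization of each component of $f^{-1}(p)$, and hence on $f^{-1}(p)$. The other positive-dimensional fibers of $X\to\mathrm{Bl}_WY$ are fibers $\PP^{n-2}$ of $E$, on which $aN+B$ is $\cO(a)$. A line bundle which is ample on every fiber of a proper map is relatively ample (see \cite[\S1.7]{Laz04}, and \cite[\S1]{Nak87} for complex spaces). As $\mathrm{Bl}_WY$ is projective, so is $X$.
\end{proof}

\section{The ample cone of the modification}\label{sec:cone}

\noindent Let $\alpha$ be an ample $\QQ$-class on $X$. Its pullback to $M$ is nef, and has a unique expression
\begin{equation}\label{eq:alpha}
\alpha=\beta-\gamma G-\tau\Pi-\eps E-\sum_{j=1}^{m+1}\eps_jE_j ,
\end{equation}
where $\beta$ is a class on $Y$. If $W$ is empty, we put $G=0$ and $\gamma=\eps$. We also set $w=\sum_j\eps_j$.

\subsection{Inequalities satisfied by every ample class}

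\begin{lem}\label{lem:coeff}
We have $\eps_j\ge0$ for all $j$, and
\[
0<\eps\le\gamma,\qquad \tau=k\eps-w,\qquad 0<\alpha\cdot Z\le\eps,\qquad w<\eps/\delta .
\]
\end{lem}

\begin{proof}
A line in a general fiber of $E$ has degree $\eps$, so $\eps>0$. A line in a fiber of $E_{m+1}\to\ell_m$ has degree $\eps_{m+1}$. For $j\le m$, take a line in a fiber of $E_j\to\ell_{j-1}$ which meets $\ell_j$. Its strict transform has degree $\eps_j-\eps_{j+1}$. Hence all $\eps_j$ are nonnegative.

Since $\alpha$ is pulled back from $X$, we have $\alpha\cdot\sigma=0$. By \eqref{eq:sigma} this says that $\tau=k\eps-w$. Using \eqref{eq:count} we deduce
\[
0<\alpha\cdot Z=\delta\tau-(k\delta-1)\eps=\eps-\delta w,
\]
which gives the last two assertions.

Suppose that $W$ is nonempty, and consider the fiber $\PP^1$ of $G$ over a point of $W\cap\overline\Gamma$. The strict transform of $\Gamma$ meets this fiber and was blown up after $W$. So the strict transform of the fiber in $M$ has degree at most $\gamma-\eps$. Hence $\eps\leq\gamma$.
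\end{proof}

\subsection{The average slope and the Seshadri constant}
Call a class on $M$ \emph{admissible} if it is pseudoeffective and has nonnegative degree on every curve whose image in $Y$ is a curve through $p$. Admissible classes form a convex cone containing $A$. Choose $m_1$ such that $\cI_\Gamma\otimes\cO(m_1(2A-\Pi))$ is globally generated on $Y_1$.

\begin{lem}\label{lem:admissible}
The classes $m_0A-G$, $A-\Pi$, $A-E_j$ and $2m_1A-E$ are admissible. Moreover, there is an integer $m_2>0$, independent of $W\subset S$, such that $m_2A-K_M$ is pseudoeffective.
\end{lem}

\begin{proof}
Let $C$ be a curve whose image in $Y$ is a curve through $p$. Then $C$ is contained neither in the preimage of $S$ nor in the fiber over $p$.

The divisor $S-G$ is effective and supported over $S$. The class $A-\Pi$ is base point free, and $\Pi-E_j$ is effective and supported over $p$ by \eqref{eq:chain}. This deals with the first three classes. The line bundle $m_1(2A-\Pi)-E$ is generated by global sections outside the preimage of $W$, so it is admissible. Adding the admissible class $m_1\Pi$ gives the fourth class.

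The last assertion now follows from
\[
K_M=K_Y+G+(n-1)\Pi+(n-2)\Bigl(E+\sum_jE_j\Bigr).\qedhere
\]
\end{proof}

\noindent Put $d_0=m_0+2m_1+k$. Like $m_2$ and $\nu$, this number does not depend on $W\subset S$.

\begin{prop}\label{prop:bounds}
Suppose that $\beta-d\gamma A$ is admissible for some $d\ge d_0+1$. Then
\begin{enumerate}[\rm(a)]
\item $c\,\eps\le nm_2/(d-d_0)$;
\item the Seshadri constant of $Z$ with respect to $\alpha$ is greater than $\eps/2$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\tau+w=k\eps$, we have
\begin{multline*}
\alpha-\bigl((d-m_0)\gamma-(2m_1+k)\eps\bigr)A\\
=(\beta-d\gamma A)+\gamma(m_0A-G)+\tau(A-\Pi)+\eps(2m_1A-E)+\sum_j\eps_j(A-E_j).
\end{multline*}
The right-hand side is admissible by Lemmas \ref{lem:coeff} and \ref{lem:admissible}. As $\eps\le\gamma$, it follows that
\begin{equation}\label{eq:key}
\alpha-(d-d_0)\eps A\quad\text{is admissible.}
\end{equation}
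Intersecting pseudoeffective classes with $\alpha^{n-1}$ gives
\[
K_X\cdot\alpha^{n-1}=K_M\cdot\alpha^{n-1}\le m_2\,A\cdot\alpha^{n-1}\le\frac{m_2\,\alpha^n}{(d-d_0)\eps},
\]
which is (a).

For (b), note that $\eps-w>\eps/2$. So it suffices to show that $\alpha-(\eps-w)D$ is nef on the blowup of $M$ along $Z$. It is positive on curves in $D$, because $N_Z^*$ is ample. It remains to prove that
\begin{equation}\label{eq:sesh}
\alpha\cdot C\ge(\eps-w)\,i(C,Z)
\end{equation}
for every curve $C\ne Z$ in $M$ which meets $Z$.

Suppose first that the image of $C$ in $Y$ is a curve. It passes through $p$. Since $Z\subset\Pi$, we have $i(C,Z)\le\Pi\cdot C\le A\cdot C$, and \eqref{eq:sesh} follows from \eqref{eq:key}.

Otherwise $C$ lies over $p$. Since $Z$ and $\ell$ are disjoint, $C$ is the strict transform of a curve $C_0\subset\Pit$ different from $Z$ and $\ell$. By \eqref{eq:chain} we have $E_j\cdot C\le E_1\cdot C=i(C_0,\ell)$. The class $-\tau\Pi-\eps E$ restricts to $\eps N-w\lambda$ on $\Pit$. Therefore
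\[
\alpha\cdot C\ge\eps\,N\cdot C_0-w\bigl(\lambda\cdot C_0+i(C_0,\ell)\bigr).
\]
In case (a) of Lemma \ref{lem:N}, the right-hand side is at least $\eps\,i(C_0,Z)$. In case (b) we have $\lambda\cdot C_0=0$, and it is at least $(\eps-w)N\cdot C_0\ge(\eps-w)\,i(C_0,Z)$. This proves \eqref{eq:sesh}.
\end{proof}

\begin{prop}\label{prop:unstable}
Let $d_*=d_0+m_2(1+\nu)$. If $\beta-d\gamma A$ is admissible for some $d\ge d_*$, then $(X,\alpha)$ is slope unstable with respect to $Z$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:bounds}, we may take $s=\eps/2$ in Lemma \ref{lem:slope}, and $c\,\eps\le n/(1+\nu)$. We have $0<\theta\le\eps$ by Lemma \ref{lem:coeff}, so
\[
0<\theta s+\frac{\nu s^2}{n+1}\le(1+\nu)\eps^2 .
\]
Together with Lemma \ref{lem:Z}, this yields
\[
\frac{I(s)}{s^{n-1}}\le\Bigl(-\frac{3n^2}{2}+n(n-1)+n\Bigr)\eps=-\frac{n^2}{2}\,\eps<0 .\qedhere
\]
\end{proof}

\section{Non-existence of extremal metrics}\label{sec:proofs}

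\subsection{Arbitrary projective manifolds}

\begin{proof}[Proof of Theorem \ref{thm:adiabatic}]
Take any point $p$ and let $W$ be empty, so that $\gamma=\eps$. The coefficients in \eqref{eq:alpha} depend linearly on $\alpha$. If $\alpha$ is close to $f^*\beta_0$, then $\beta$ is close to $\beta_0$ and $\eps$ is close to zero. Hence $\beta-d_*\eps A$ is ample on $Y$, and so admissible. By Proposition \ref{prop:unstable}, the pair $(X,\alpha)$ is slope unstable, and therefore K-unstable.
\end{proof}

\subsection{Manifolds satisfying \eqref{F}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We make the choices in the order $p$, $\Gamma$, $S$, $W$.

\smallskip
\noindent\emph{Step 1: the point.} A class with degree zero on every $C_i$ is pseudoeffective together with its negative, so it is zero. Thus the $C_i$ span $H^{n-1,n-1}(Y,\RR)$. By the hard Lefschetz theorem, $H^{1,1}(Y,\RR)$ is then spanned by rational classes. The cone
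\[
\cP=\{\beta\in H^{1,1}(Y,\RR):\beta\cdot C_i\ge0\text{ for all }i\}
\]
is generated by finitely many rational classes $\beta_a$, which are pseudoeffective by \eqref{F}. For each $a$ and each integer $j\ge1$, choose an effective $\QQ$-divisor in the big class $\beta_a+A/j$. Let $p$ be a point outside these countably many divisors and outside $\bigcup C_i$. Then every class in $\cP$ has nonnegative degree on every curve through $p$. So its pullback to $M$ will be admissible. Construct $\Gamma$ as in Lemma \ref{lem:Gamma}.

\smallskip
\noindent\emph{Step 2: the center $W$.} Pick a point $o\in\overline\Gamma$ different from $p$ and outside $\bigcup C_i$. Take $m_0$ so large that the ideal of $\{o\}\cup\bigcup C_i$ is globally generated after twisting by $m_0A$, and that $H^0(Y,T_Y(-m_0A))=0$. Let $S\in|m_0A|$ be a general divisor containing $o$ and all the $C_i$. Then $p\notin S$, and $S$ is smooth outside the finite singular set of the reduced curve $\bigcup C_i$. Here we use Bertini's theorem, and the fact that a general section of a globally generated bundle of rank $n-1\ge2$ on a curve has no zeros.

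The constant $d_*$ is now determined. Fix an integer $d\ge d_*$ so large that $K_Y+(m_0+d)A$ is ample and $H^0(S,T_Y|_S(-dA))=0$. Let $S_d\in|dA|$ be a general divisor through $o$, and put
\[
W=S\cap S_d .
\]
Then $W$ is a connected submanifold of codimension two with ample canonical bundle. It meets $\overline\Gamma$ and contains no $C_i$. Let $X$ be the projective manifold constructed in Section \ref{sec:model} from these data.

\smallskip
\noindent\emph{Step 3: instability.} Let $\alpha$ be any ample $\QQ$-class on $X$, written as in \eqref{eq:alpha}, and let $C_i'\subset M$ be the strict transform of $C_i$. Since $C_i\subset S$, the ideal of $W$ restricts on $C_i$ to the ideal of $S_d$. Hence $G\cdot C_i'=dA\cdot C_i$. Since $p\notin C_i$, we also have $E\cdot C_i'\ge0$ and $\Pi\cdot C_i'=E_j\cdot C_i'=0$. Therefore
\[
0\le\alpha\cdot C_i'\le(\beta-d\gamma A)\cdot C_i\qquad\text{for all }i.
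\]
So $\beta-d\gamma A$ lies in $\cP$, and is admissible by Step 1. Proposition \ref{prop:unstable} now proves (i).

\smallskip
\noindent\emph{Step 4: vector fields.} A holomorphic vector field on $X$ descends to a vector field $v$ on $Y$, by Hartogs' theorem. The flow of $v$ preserves the set $W\cup\overline\Gamma$ over which $f$ is not an isomorphism, and so preserves its irreducible component $W$. Thus $v$ is tangent to $W$. As $K_W$ is ample, $v$ vanishes along $W$. Then $v|_S$ comes from $H^0(S,T_Y|_S(-dA))=0$, and hence $v$ comes from $H^0(Y,T_Y(-m_0A))=0$. So $X$ has no nonzero holomorphic vector fields, and every extremal metric on $X$ is cscK.

\smallskip
\noindent\emph{Step 5: real classes.} By LeBrun--Simanca \cite{LS94}, the set of K\"ahler classes on $X$ containing an extremal metric is open in $H^{1,1}(X,\RR)$. By Step 1 and the construction, $H^{1,1}(X,\RR)$ is spanned by rational classes. If this open set were nonempty, some ample $\QQ$-class would contain a cscK metric. That class would be K-semistable by \cite{Don05}, contradicting (i). This proves (ii).
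\end{proof}

\begin{rem}
Property \eqref{F} is used to pass from finitely many inequalities on curves to the admissibility of $\beta-d\gamma A$, and to ensure that rational classes are dense. It fails for abelian varieties of dimension at least two, for example. For manifolds not satisfying \eqref{F} we claim only Theorem \ref{thm:adiabatic}.
\end{rem}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{cor:kodaira}]
The Kodaira dimension is a birational invariant, so it suffices to find an $n$-fold $Y$ satisfying \eqref{F} for each $\kappa$. For $\kappa=-\infty$, $0$ and $n$, take smooth hypersurfaces in $\PP^{n+1}$ of degrees $1$, $n+2$ and $n+3$ respectively. They have $b_2=1$.

For $1\le\kappa\le n-1$, let $Y\subset\PP^\kappa\times\PP^{n+1-\kappa}$ be a general hypersurface of bidegree $(\kappa+2,\,n+2-\kappa)$ containing a fixed line $C_1$ in a fiber of the second projection. It is smooth, as in Step 2 above. By the Lefschetz theorem, $H^2(Y,\RR)$ is spanned by the two hyperplane classes $H_1$ and $H_2$. We have $K_Y=H_1$, so $Y$ has Kodaira dimension $\kappa$. Let $C_2$ be a curve in a fiber of $Y\to\PP^\kappa$. A class which is nonnegative on $C_1$ and $C_2$ is a nonnegative combination of $H_1$ and $H_2$. Hence \eqref{F} holds.
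\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flop}]
By \cite[Corollary B]{BJT}, if a compact K\"ahler manifold has a cscK metric and no nonzero holomorphic vector fields, then its blowup along any submanifold has a cscK metric. The blowup again has no nonzero holomorphic vector fields. By induction, $M_m$ and $M=M_{m+1}$ admit cscK metrics. The map $\mu:M\to X$ is a smooth blowdown. If $n=3$, then $N_{\ell_m}\cong\cO(-1)^{\oplus2}$, and $X$ is the Atiyah flop of $M_m$ along $\ell_m$.
\end{proof}

\end{document}
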